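# Stability of the Brunn–Minkowski inequality in high dimension using multiscale decompositions

Claude

*Autonomous unpublished manuscript*

## Abstract

If $A,B\subseteq\mathbb R^n$ have the same volume, the Brunn–Minkowski inequality says that the set $(A+B)/2$ of midpoints is at least as large. When it is larger only by a factor $1+\delta$, one expects $A$ and $B$ to be nearly translates of one convex set. For convex $A$ and $B$, Figalli, Maggi and Pratelli bounded the distance between them by $\mathrm{poly}(n)\sqrt\delta$. For arbitrary measurable sets, the bound $C_n\sqrt\delta$ was proved by Figalli, van Hintum and Tiba, but it was not known whether $C_n$ can be taken polynomial in $n$.

We show that it can. We also show that both sets are within $O(n\delta^c)$ of a convex set, for an absolute constant $c>0$, and we prove the corresponding statement for the Prékopa–Leindler inequality with arbitrary functions. The sharp exponent comes from a decomposition of the two sets into matched axis-aligned boxes that are refined only near the boundary. This adapts the Whitney decompositions that Narayanan, Rajaraman and Srivastava used for sampling from a cold start. The other main ingredient is a procedure that turns approximate midpoint convexity into convexity with a loss polynomial in the dimension.

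## 1 Introduction

Let $A,B\subseteq\mathbb R^n$ be measurable sets of equal positive finite volume, and suppose that
$$\left|\tfrac12(A+B)\right|\le(1+\delta)|A|,\tag{1}$$
where the left side is an outer measure. The Brunn–Minkowski inequality forces $\delta\ge0$. If $\delta=0$, then up to null sets $A$ and $B$ are translates of one convex set. The *stability* problem asks for a quantitative form of this fact, and in particular for the best $C_n$ in
$$\inf_{b\in\mathbb R^n}|A\,\triangle\,(B+b)|\le C_n\sqrt\delta\,|A|.\tag{2}$$
Comparing the unit cube with a box whose sides are alternately $e^{t}$ and $e^{-t}$ shows that the exponent $1/2$ is optimal and that $C_n\ge c\sqrt n$.

For convex sets, Figalli, Maggi and Pratelli [FMP09] proved (2) with $C_n$ polynomial in $n$. The degree was lowered by Segal [Seg12], Harutyunyan [Har18], and Kolesnikov and Milman [KM22]. Eldan and Klartag [EK14] studied the role of the dimension for other distances.

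Progress without convexity has been slower. Christ [Chr12] proved a qualitative statement. Figalli and Jerison [FJ17] obtained a power of $\delta$ whose exponent deteriorates rapidly with $n$. The case of one convex set was treated in [BJ17, CM17], and the case $A=B$ by van Hintum, Spink and Tiba [vHST22]. Finally, Figalli, van Hintum and Tiba [FvHT23, FvHT24] proved (2) for all measurable sets, and then the analogous statement for the Prékopa–Leindler inequality [FvHT25]. Earlier bounds for that inequality appear in [BD21, BFR24].

To our knowledge, no result for two arbitrary sets gives a polynomial bound on $C_n$, or any information when $\delta$ is an inverse polynomial in $n$.

### 1.1 Contributions

Our main result removes the convexity assumption from the polynomial bound of [FMP09].

**Theorem 1.1** (see Section 6). *There is an absolute constant $C$ such that the following holds for all $n\ge2$ and $\delta>0$. If measurable sets $A,B\subseteq\mathbb R^n$ of equal positive finite volume satisfy (1), then*
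$$\inf_{b\in\mathbb R^n}|A\,\triangle\,(B+b)|\le n^{C}\sqrt\delta\,|A|.$$

The proof relies on a second result, which finds the convex set. We state it for functions.

**Theorem 1.2** (see Section 5). *There are absolute constants $C,c>0$ such that the following holds. Let $f,g$ be Borel probability densities on $\mathbb R^n$, and let $h$ be a Borel function with $\int h\le1+\delta$ and $h(\frac{x+y}2)\ge\sqrt{f(x)g(y)}$ for all $x,y$. Then there are a log-concave probability density $F$ and a vector $b$ such that*
$$\|f-F\|_1+\|g(\cdot+b)-F\|_1\le Cn\,\delta^{c}.$$

**Corollary 1.3.** *Under the assumptions of Theorem 1.1, there are a convex set $K$ and a vector $b$ such that $|A\triangle K|+|(B+b)\triangle K|\le Cn\,\delta^c|A|$.*

We make no attempt to optimize $C$ or $c$, and the values given by the proof are far from the truth. In particular, we obtain the sharp exponent of $\delta$ in Theorem 1.1 only.

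### 1.2 Discussion

The results of [vHST22, FvHT23] also control convex hulls, and no such control is possible with polynomial constants. Indeed, let $A=B$ be a ball together with one distant point. Then $\delta=2^{-n}$, while the convex hull is arbitrarily large. The set $K$ in Corollary 1.3 therefore cannot be required to contain $A$. The recent proof of the Kannan–Lovász–Simonovits conjecture (see [BKL26]) concerns measures that are already log-concave, and we do not use it.

Our approach to Theorem 1.1 comes from the work of Narayanan, Rajaraman and Srivastava [NRS22] on random walks in convex bodies. Earlier analyses of coordinate hit-and-run discarded a layer near the boundary. They instead tile the body by Whitney cubes [Whi34] that shrink towards the boundary. They control the outermost part of the body by comparing the outer end of each needle with the part just inside it. Every loss in their argument is polynomial in $n$.

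We borrow this strategy, though not their theorems. Here the boxes come in pairs, one for $A$ and one for $B$, and the stopping rule refers to the set of midpoints.

Cutting two sets by parallel hyperplanes into parts of equal volume goes back to Hadwiger and Ohmann [HO56]. Arguments with fibres and their lengths appear in [Chr12, FJ17], and the use of optimal transport follows McCann [McC97]. Section 4 uses a maximal matching of violating pairs, a standard device in property testing [FLN+02]. The idea of optimizing over such matchings appears in [CS13]. We use the theorem of [FvHT25] as a black box, in dimensions one and two only.

### 1.3 Technical overview

**Matched boxes.** We cut $A$ and $B$ repeatedly at the medians of their coordinates. At each depth of the resulting tree, the matched pieces have average deficit at most $\delta$. Using two-dimensional marginals, we attach a translation vector to each pair of pieces. This vector changes little from a pair to its children.

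**Refining only near the boundary.** Each level of the tree costs $\mathrm{poly}(n)\sqrt\delta$. Refining everywhere would take about $n\log(1/\delta)$ levels and would miss the sharp bound. We therefore stop as soon as the average of the two boxes lies inside $(A+B)/2$. The mass of the pairs that are still being refined then decays geometrically, and the costs can be summed.

**Finding a convex function.** The preceding steps need $A$ to be almost invariant under small translations, and we deduce this from Theorem 1.2. After smoothing, that theorem reduces to showing that an approximately midpoint-convex function $V$ is close to a convex one. Examining random segments is not enough in high dimension [RV04]. We start from the fact that $V+\kappa|x|^2/2$ is convex for large $\kappa$, and lower $\kappa$ by factors $1-\Theta(1/n)$, deleting violating pairs as they appear. The convexity already gained lets us rematch the deleted points so that the segments between them do not crowd together. Points on these segments then certify that little mass was deleted. The losses of the different stages add rather than multiply.

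### 1.4 Open problems

Harutyunyan [Har18] conjectured that, in our normalization, the optimal $C_n$ for convex sets has order $\sqrt n$. We know no obstruction to the same order for arbitrary sets. It would also be interesting to prove Theorem 1.2 with $c=1/2$ and a polynomial constant, and to treat $tA+(1-t)B$ with the optimal dependence on $t$.

## 2 Preliminaries

The letters $C,c$ denote positive absolute constants that may change between occurrences. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. Total variation distance is denoted by $d$, so $d(f,g)=\frac12\|f-g\|_1$ for densities. We write $\tau_vf=f(\cdot-v)$. When a pair $(f,g)$ is fixed, $X\sim f$ and $Y\sim g$.

### 2.1 Tight pairs

**Definition 2.1.** Probability densities $f,g$ form a *$\delta$-tight pair* if there is a Borel function $h$, called a *witness*, with $\int h\le1+\delta$ and $h(\frac{x+y}2)\ge\sqrt{f(x)g(y)}$ for all $x,y$.

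The Prékopa–Leindler inequality says that necessarily $\delta\ge0$.

**Lemma 2.2.** *A $\delta$-tight pair remains $\delta$-tight if $f$ and $g$ are translated separately, pushed forward by the same surjective linear map, or convolved with the same (possibly degenerate) Gaussian.*

*Proof.* In the first case, translate $h$ by the average of the two vectors. In the other two cases, apply the same operation to $h$. Then use the Prékopa–Leindler inequality on the fibres of the map or on the support of the Gaussian. ∎

**Theorem 2.3** ([FvHT25], in dimensions one and two). *If $(f,g)$ is $\delta$-tight on $\mathbb R$ or $\mathbb R^2$, there are a log-concave probability density $F$ and a vector $b$ with $d(f,F)+d(g,\tau_bF)\lesssim\sqrt\delta$.*

Marginals may be infinite on null sets. This is harmless, since one can truncate $f,g,h$ at a common height and let the height grow.

We recall two facts on optimal transport. Any probability density $\nu$ is pushed to any other by the gradient of a convex function $\psi$. When both have bounded support, the resulting coupling maximizes the expected inner product [Bre91, McC95]. The second fact follows from the change of variables formula and the log-concavity of the determinant [McC97, Theorem 4.4], [AGS08, §9.3].

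**Lemma 2.4.** *Let $P$ have a density, let $\psi_0,\psi_1$ be convex, and suppose that $x=\nabla\psi_0(P)$ and $y=\nabla\psi_1(P)$ have densities $\rho_0$ and $\rho_1$. Then for $0<t<1$ the point $z=(1-t)x+ty$ has a density $\rho_t$, and almost surely $\rho_t(z)\le\rho_0(x)^{1-t}\rho_1(y)^t$.*

**Lemma 2.5.** *Let $(f,g)$ be $\delta$-tight, let $\theta$ be a unit vector, and let $\bar f$ be the marginal of $f$ on $\theta^\perp$. There is a measurable $\eta\ge0$ with $\int\eta\bar f\lesssim\sqrt\delta$ such that, for $\bar f$-almost every $x'$, the conditional density of $f$ on $x'+\mathbb R\theta$ is within $\eta(x')$ of a log-concave density.*

*Proof.* Let $\bar g,\bar h$ be the corresponding marginals, and let $T$ be a gradient of a convex function that pushes $\bar f$ to $\bar g$. Draw $x'\sim\bar f$ and put $z'=(x'+Tx')/2$. The conditional densities of $f$ over $x'$ and of $g$ over $Tx'$ form a $\delta(x')$-tight pair, where
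$$1+\delta(x')=\bar h(z')\big/\sqrt{\bar f(x')\bar g(Tx')}.$$
Let $\rho$ be the density of $z'$. Lemma 2.4 gives $\mathbb E[1+\delta(x')]\le\mathbb E[\bar h(z')/\rho(z')]\le1+\delta$. Now apply Theorem 2.3 on each line, with $\eta=C\sqrt{\delta(x')}$. ∎

### 2.2 Geometric facts

Our densities need not have moments, so we measure their spread by quantiles. The *width* $w(Z)$ of a real random variable $Z$ is the least length of a closed interval of probability at least $1/2$. We put
$$w_f(\theta)=w(\theta\cdot X),\qquad\|v\|_f=\sup_{\theta\ne0}\frac{\theta\cdot v}{w_f(\theta)}.$$

**Lemma 2.6.** *Let $Z$ be within $\eta\le1/10$ of a log-concave law with standard deviation $s$, and let $w=w(Z)$. Then $w\asymp s$, and:*

1. *$\Pr[Z\in I]\lesssim|I|/w+\eta$ for every interval $I$.*
2. *$\Pr[|Z-m|>tw]\lesssim e^{-ct}+\eta$ for every median $m$ and every $t>0$.*
3. *$c\min\{1,|t|/w\}-2\eta\le d(Z,Z+t)\lesssim|t|/w+\eta$ for every real $t$.*

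*Proof.* A log-concave density with standard deviation $s$ is at most $1/s$ and has exponential tails at scale $s$ [LV07, §5]. It gives mass at least $3/4$ to the interval of radius $2s$ about its mean. This yields $w\asymp s$ and the first two items. The distance between a unimodal density and its translate by $t$ is the largest mass of an interval of length $|t|$, which yields the third. ∎

We say that $f$ is in *standard position* if $0$ is a median of each coordinate and
$$w_f(e_i)\le1\ \text{ for all }i,\qquad w_f(\theta)\ge\tfrac12\|\theta\|_\infty\ \text{ for all }\theta.\tag{3}$$

**Lemma 2.7.** *Every probability density has an affine image in standard position.*

*Proof.* We use Auerbach's argument. The function $w_f$ is even and homogeneous. Since $f$ is a density, $w_f$ is bounded above and away from zero on the unit sphere. Choose $\theta_1,\dots,\theta_n$ with $w_f(\theta_i)\le1$ whose determinant is, in absolute value, at least half the supremum over such choices. If $\theta=\sum c_i\theta_i$, then replacing $\theta_i$ by $\theta/w_f(\theta)$ shows that $|c_i|\le2w_f(\theta)$. Take the $\theta_i\cdot x$ as coordinates and translate. ∎

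In standard position, every slab of width less than $1/(2\sqrt n)$ has mass less than $1/2$. The next lemma compares a density with its radial contractions.

**Lemma 2.8.** *Let $F$ be a log-concave probability density that gives mass less than $3/4$ to every slab of width less than $1/(2\sqrt n)$. Then for every unit vector $\theta$,*
$$\int_{\theta^\perp}\sup_tF(x'+t\theta)\,dx'\lesssim n^{3/2}.$$

*Proof.* Translate so that $Z\sim F$ has mean zero. By Chebyshev's inequality, its standard deviation in each direction is at least $1/(8\sqrt n)$. An isotropic log-concave density is at least $e^{-Cn}$ times its supremum on the ball of radius $1/9$ [LV07, Theorem 5.14]. Hence $F(y)\ge e^{-Cn}\sup F$ whenever $|y|\le r:=1/(72\sqrt n)$.

For such $y$ and $0<t<1/2$, log-concavity gives $F((1-t)x+ty)\ge e^{-Cnt}F(x)$. So the density of $(1-t)Z+ty$ is at most $e^{Cnt}F$, and it is within $Cnt$ of $F$. Taking $y=0$ and $y=r\theta$, we get $d(F,\tau_{tr\theta}F)\lesssim nt$. Divide by $tr$ and let $t\to0$. Since $F$ is unimodal on each line, Fatou's lemma gives the claim. ∎

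Finally, we use the isoperimetric inequality for log-concave measures [AK91, LS93] in its functional form. If $F$ is log-concave on a convex body $\Omega$ and $r$ is Lipschitz, there is a constant $r_0$, a median of $r$, such that
$$\int_\Omega|r-r_0|\,F\lesssim\operatorname{diam}(\Omega)\int_\Omega|\nabla r|\,F.\tag{4}$$

## 3 Matched decompositions

### 3.1 The tree of boxes

Fix a $\delta$-tight pair $(f,g)$ with witness $h$. A *box* is a product of half-open intervals, possibly unbounded. We construct a binary tree in which a node at depth $k$ is a pair of boxes $P=(Q,Q')$ with $\int_Qf=\int_{Q'}g=2^{-k}$. We write
$$f_P=2^kf\mathbf 1_Q,\qquad g_P=2^kg\mathbf 1_{Q'},\qquad \delta_P=2^k\int_{(Q+Q')/2}h\;-1.$$
The pair $(f_P,g_P)$ is $\delta_P$-tight, so $\delta_P\ge0$.

The root is $(\mathbb R^n,\mathbb R^n)$. To split a node at depth $k$, let $i\equiv k+1\pmod n$, and let $a,a'$ be medians of the $i$th coordinate under $f_P$ and $g_P$. The children are
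$$(Q\cap\{x_i\le a\},\ Q'\cap\{x_i\le a'\})\quad\text{and}\quad(Q\cap\{x_i>a\},\ Q'\cap\{x_i>a'\}).$$
Their average boxes are the two parts into which the hyperplane $x_i=(a+a')/2$ divides $(Q+Q')/2$. Hence $\delta_P$ is the mean of the deficits of the children of $P$.

Let $P_0,P_1,\dots$ be a uniformly random branch. Then
$$\mathbb E\,\delta_{P_k}\le\delta\ \text{ for all }k,\qquad\delta_{P'}\le2\delta_P\ \text{ for each child $P'$ of $P$}.\tag{5}$$
If we draw $X\sim f_{P_k}$ and $Y\sim g_{P_k}$ given $P_k$, then unconditionally $X\sim f$ and $Y\sim g$.

### 3.2 Translation vectors

A real number $\beta$ is an *$\eta$-shift in direction $\theta$* for the pair $(f,g)$ if $d(\theta\cdot X+\beta,\ \theta\cdot Y)\le\eta$.

**Lemma 3.1.** *Let $(f,g)$ be $\delta$-tight with $\delta\le c$. Then $w_g\asymp w_f$, and:*

1. *For each subspace $E$ of dimension at most two, there is a vector $b_E$ such that $\theta\cdot b_E$ is a $C\sqrt\delta$-shift for every nonzero $\theta\in E$.*
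2. *Let $\sqrt\delta\le\eta\le c$, and let $\beta$ be an $\eta$-shift in direction $\theta$. Every $\eta$-shift $\beta'$ in this direction satisfies $|\beta-\beta'|\lesssim\eta\,w_f(\theta)$. Conversely, if $|\beta-\beta'|\le\eta\,w_f(\theta)$, then $\beta'$ is a $C\eta$-shift.*

*Proof.* Apply Theorem 2.3 to the marginals on $E$. This gives item 1. It also shows that $\theta\cdot X$ and $\theta\cdot Y$ are within $C\sqrt\delta$ of translates of one log-concave law. The rest follows from Lemma 2.6. ∎

Put $\delta_0=c\,n^{-6}$ with $c$ sufficiently small.

**Lemma 3.2.** *If $(f,g)$ is $\delta$-tight with $\delta\le\delta_0$, there is a vector $b$ such that $\theta\cdot b$ is a $Cn^3\sqrt\delta$-shift in every direction $\theta$.*

*Proof.* The statement is affine invariant, so assume that $f$ is in standard position. By Lemma 2.6, each coordinate satisfies $|X_i|\le Cn$ with probability at least $1-1/(2n)$. Hence $w_f(\theta)\lesssim n^2\|\theta\|_\infty$.

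Fix a $C\sqrt\delta$-shift $\beta(\theta)$ for each $\theta\neq0$. Set $\beta(0)=0$ and $b_i=\beta(e_i)$. Given $\theta$, let $\theta^k=(\theta_1,\dots,\theta_k,0,\dots,0)$. On $E=\operatorname{span}(\theta^{k-1},e_k)$, Lemma 3.1 gives $|\beta(\xi)-\xi\cdot b_E|\lesssim\sqrt\delta\,w_f(\xi)$. Using this for $\xi=\theta^{k-1},\theta^k,e_k$, we get
$$|\beta(\theta^k)-\beta(\theta^{k-1})-\theta_kb_k|\lesssim n^2\sqrt\delta\,\|\theta\|_\infty.$$
Summing over $k$ and using (3) gives $|\beta(\theta)-\theta\cdot b|\lesssim n^3\sqrt\delta\,w_f(\theta)$. Lemma 3.1 completes the proof. ∎

For each node with $\delta_P\le\delta_0$, let $b_P$ be the vector given by Lemma 3.2 for $(f_P,g_P)$. For the other nodes put $b_P=0$.

**Lemma 3.3.** *If $\delta_P\le\delta_0/2$ and $P'$ is a child of $P$, then $\|b_P-b_{P'}\|_{f_{P'}}\lesssim n^3\sqrt{\delta_P}$.*

*Proof.* Fix $\theta\ne0$, and let $i$ be the coordinate that is cut at $P$. By Theorem 2.3, the marginal $\nu$ of $g_P$ on $\operatorname{span}(e_i,\theta)$ is within $\eta=C\sqrt{\delta_P}$ of a translate $\mu$ of the marginal of $f_P$. Let $\alpha$ be the inner product of $\theta$ with this translation vector.

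Let $H_\mu$ and $H_\nu$ be the half-spaces that select the child $P'$, so that $\mu(H_\mu)=\nu(H_\nu)=1/2$. They are nested, so $\mu(H_\mu\triangle H_\nu)\le\eta$. Hence $\mu(\cdot\mid H_\mu)$ and $\nu(\cdot\mid H_\nu)$ are within $3\eta$ of each other. Thus $\alpha$ is a $C\sqrt{\delta_P}$-shift in direction $\theta$ for both $P$ and $P'$. By (5) and Lemmas 3.1 and 3.2,
$$|\theta\cdot(b_P-b_{P'})|\lesssim n^3\sqrt{\delta_P}\,\big(w_{f_P}(\theta)+w_{f_{P'}}(\theta)\big).$$
Finally, $f_{P'}\le2f_P$. So an interval of probability $1/2$ for the child has probability at least $1/4$ for the parent, and Lemma 2.6 gives $w_{f_P}(\theta)\lesssim w_{f_{P'}}(\theta)$. ∎

## 4 From midpoint convexity to convexity

In this section, $\Lambda\ge n$ is larger than a suitable absolute constant.

**Proposition 4.1.** *Let $\Omega$ be a ball of radius at most $\Lambda$ centred at the origin. Let $\varphi=e^{-V}$ satisfy $\int\varphi\le1$ and $\int_\Omega\varphi\ge1/2$. Suppose that $V\in C^3(\mathbb R^n)$, that $|\nabla V|\le\Lambda$ on $\Omega$, and that $\nabla^2V$ and $\nabla^3V$ have operator norm at most $\Lambda$ everywhere. Suppose also that a Borel function $h$ satisfies*
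$$h\left(\tfrac{x+y}2\right)\ge\sqrt{\varphi(x)\varphi(y)}\ \text{ for all }x,y,\qquad\int(h-\varphi)\le\Lambda^{-50}.$$
*Then there is a log-concave function $F$ on $\Omega$ with $\int_\Omega|\varphi-F|\lesssim\Lambda^{-2}$.*

We first set up some notation. Put $\eta=\Lambda^{-30}$ and $\gamma=1/(128n)$. Call $z$ *good* if $h(z)\le e^\eta\varphi(z)$, and *bad* otherwise. Since $h\ge\varphi$ everywhere,
$$\int_{\rm bad}h\le\frac2\eta\int(h-\varphi)\le2\Lambda^{-20}.\tag{6}$$
For good $z$ and every $v$,
$$V(z)\le\tfrac12\big(V(z+v)+V(z-v)\big)+\eta.\tag{7}$$

Define $D(y,x)=V(y)-V(x)-\nabla V(x)\cdot(y-x)$. A Borel set $G\subseteq\Omega$ is *$\kappa$-convex* if $D(y,x)\ge-\frac\kappa2|x-y|^2$ for all $x,y\in G$. For such a set, the convex function
$$W_\kappa(z)=\sup_{x\in G}\Big\{V(x)+\tfrac\kappa2|x|^2+(\nabla V(x)+\kappa x)\cdot(z-x)\Big\}\tag{8}$$
agrees with $V+\frac\kappa2|\cdot|^2$ on $G$. It has subgradient $\nabla V(x)+\kappa x$ at each $x\in G$.

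**Lemma 4.2.** *Let $G\subseteq\Omega$ be a $\kappa$-convex set of good points, where $\kappa\ge\Lambda^{-5}$. Then $G$ has a $(1-\gamma)\kappa$-convex subset $G'$ with $\int_{G\setminus G'}\varphi\le2\Lambda^{-8}$.*

*Proof.* Call $(x,y)$ *violating* if $D(y,x)<-\frac12(1-\gamma)\kappa|x-y|^2$.

**Part 1: matching the violating pairs.** The violating pairs form an open set that avoids the diagonal. Write it as a countable union of products $U_i\times U_i'$ of open sets, and process these in order.

At step $i$, consider the points of $G$ that remain in $U_i$ and in $U_i'$. Delete the one of these two sets that has smaller $\varphi$-mass, together with a subset of equal mass of the other. Couple the two deleted sets by a product measure whose total mass is this common value.

The remaining set $G'$ contains no violating pair. The couplings add up to a measure $\pi$ on violating pairs whose marginals are at most $\varphi\mathbf 1_G$. If its total mass is $m$, then $\int_{G\setminus G'}\varphi=2m$. We assume $m>0$ and show that $m\le\Lambda^{-8}$.

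**Part 2: separating the marginals.** Put $\ell_0=\Lambda^{-7}$. At a good point $x$, applying (7) with $|v|=\ell_0$ and Taylor's theorem gives $\nabla^2V(x)\succeq-(2\eta/\ell_0^2+\Lambda\ell_0/3)I$. Hence $D(y,x)\ge-\frac12\Lambda^{-6}|x-y|^2$ whenever $|x-y|\le\ell_0$. So every violating pair in $G$ has $\ell_0<|x-y|\le2\Lambda$.

Classify these pairs by:

- a dyadic range $\ell\le|x-y|<2\ell$, where $\ell\ge\ell_0$;
- a coordinate $i$ with $|x_i-y_i|\ge\ell/\sqrt n$;
- the interval containing $x_i$, in a partition of the line into intervals of length $\ell/(2\sqrt n)$.

There are at most $\Lambda^{11}$ classes. Restrict $\pi$ to the heaviest class and normalize it to a probability measure. Its marginals $\rho_0,\rho_1$ are then at most $K\varphi\mathbf 1_G$, where $K=\Lambda^{11}/m$. They are carried by two sets at distance at least $\ell/(2\sqrt n)$ from each other.

**Part 3: rematching.** Let $W=W_\kappa+\frac12\gamma\kappa|\cdot|^2$ and $p(x)=\nabla V(x)+(1+\gamma)\kappa x$. For $x,y\in G$, put
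$$D_W(y,x)=W(y)-W(x)-p(x)\cdot(y-x)=D(y,x)+\tfrac12(1+\gamma)\kappa|x-y|^2\ge0.$$
Under $\pi$ we have $D_W(y,x)\le\gamma\kappa|x-y|^2\le4\gamma\kappa\ell^2$.

Since $W$ is strongly convex, its Legendre transform $W^*$ has Lipschitz gradient, and $x=\nabla W^*(p(x))$ on $G$. Therefore $p(x)$ has a density when $x\sim\rho_0$. Choose a convex $\psi$ such that $y=\nabla\psi(p(x))$ has law $\rho_1$. From now on, $(x,y)$ has this new joint law.

The new coupling maximizes $\mathbb E[p(x)\cdot y]$ for the given marginals, so it minimizes $\mathbb E D_W$. By Markov's inequality and Part 2, with probability at least $1/2$,
$$D_W(y,x)\le8\gamma\kappa\ell^2\le32\gamma n\kappa|x-y|^2=\tfrac14\kappa|x-y|^2.$$
On this event,
$$D(y,x)\le-\tfrac14\kappa|x-y|^2.\tag{9}$$

**Part 4: finding bad points.** Choose $J$ with $\Lambda^7\le2^J\le2\Lambda^7$, and put $z_j=x+2^{-j}(y-x)$. If $z_1,\dots,z_j$ are good, then (7) and induction give
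$$V(z_j)\le(1-2^{-j})V(x)+2^{-j}V(y)+2\eta.\tag{10}$$
Suppose that $z_1,\dots,z_J$ are all good. Comparing (10) with the Taylor expansion of $V(z_J)$ at $x$ gives
$$D(y,x)\ge-\tfrac12\Lambda2^{-J}|x-y|^2-2^{J+1}\eta\ge-\tfrac18\kappa|x-y|^2.$$
Here we used $\kappa\ge\Lambda^{-5}$ and $|x-y|^2\ge\ell_0^2/(4n)$. This is incompatible with (9). So with probability at least $1/2$, some $z_j$ with $1\le j\le J$ is bad.

Fix $j$, put $t=2^{-j}$, and let $\rho_t$ be the density of $z_j$. Both $x$ and $y$ are gradients of convex functions evaluated at $p(x)$, so Lemma 2.4 gives
$$\rho_t(z_j)\le K\varphi(x)^{1-t}\varphi(y)^t.$$
If $z_1,\dots,z_{j-1}$ are good, then (10) gives
$$h(z_j)\ge\sqrt{\varphi(x)\varphi(z_{j-1})}\ge e^{-\eta}\varphi(x)^{1-t}\varphi(y)^t.$$
Thus, if $z_j$ is the first bad point, it lies in the set of bad points where $\rho_t\le2Kh$. By (6), this has probability at most $4K\Lambda^{-20}$.

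Summing over $j$ gives $1/2\le4JK\Lambda^{-20}$. Hence $m\le8J\Lambda^{-9}\le\Lambda^{-8}$. ∎

*Proof of Proposition 4.1.* The good points of $\Omega$ form a $\Lambda$-convex set. Apply Lemma 4.2 until the parameter is at most $\Lambda^{-5}$, which takes $O(n\log\Lambda)\le\Lambda^2$ applications. Together with (6), this gives a $\kappa$-convex set $G$ with
$$\kappa\le\Lambda^{-5},\qquad\int_{\Omega\setminus G}\varphi\le\Lambda^{-4}.$$
Let $F=e^{-W_\kappa}$ on $\Omega$, with $W_\kappa$ as in (8). On $G$ we have $F\le\varphi\le e^{\Lambda^{-3}}F$. Hence $\int_\Omega(\varphi-F)_+\lesssim\Lambda^{-3}$ and $\int_GF\ge1/4$.

It remains to show that $F$ has little extra mass outside $G$. The function $r=\min\{\varphi/F,1\}$ is Lipschitz on $\Omega$ and equals $1$ on $G$, so its gradient vanishes almost everywhere on $G$. Since $|\nabla W_\kappa|\le2\Lambda$,
$$\int_\Omega|\nabla r|F\le\int_{\Omega\setminus G}\varphi\,|\nabla V-\nabla W_\kappa|\le3\Lambda^{-3}.$$
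By (4), there is $r_0\in[0,1]$ with $\int_\Omega|r-r_0|F\lesssim\Lambda^{-2}$. Restricting this integral to $G$ shows that $1-r_0\lesssim\Lambda^{-2}$. Since $\int_\Omega rF\le1$, it follows that $\int_\Omega F\lesssim1$. Therefore
$$\int_\Omega(F-\varphi)_+=\int_\Omega(1-r)F\lesssim\Lambda^{-2}.\qquad∎$$

## 5 Closeness to a log-concave density: Proof of Theorem 1.2

Let $L\ge n$ exceed a sufficiently large absolute constant. We show that if $\delta\le L^{-C_0}$ for a suitable absolute constant $C_0$, then the two distances in the theorem are $O(1/L)$. The theorem follows by taking $L=\delta^{-1/C_0}$, since it is trivial when this value of $L$ is too small.

Put $\sigma=L^{-16}$, $\Lambda=L^{110}$ and $\delta_1=L^{-C_1}$, where $C_1$ is a large absolute constant. We take $C_0=2C_1+4$.

**Truncation.** Put $f$ in standard position, and translate $g$ so that its coordinates have median $0$. By Lemmas 2.6 and 3.1, each density has mass at most $Cn(e^{-cL}+\sqrt\delta)\le\delta_1/10$ outside $[-L,L]^n$. Restrict both to this cube and normalize. The new pair, which we again call $(f,g)$, is $\delta_1$-tight. It suffices to prove the claim for this pair.

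**Aligning the two densities.** Build the tree of Section 3.1 down to depth $N=nj$, where $j=\lceil\log_2(1/\delta_1)\rceil$. Draw $X$ and $Y$ from the node $P_N$ of a random branch, and put $b=b_{P_0}$.

By (5), with probability at least $1-(N+1)\sqrt{\delta_1}$ all the nodes on the branch have deficit at most $\sqrt{\delta_1}$. All coordinate widths are at most $2L$. So on this event, Lemma 3.3 gives
$$\|b_{P_N}-b\|_\infty\lesssim Nn^3L\,\delta_1^{1/4}.$$
On the same event, the $i$th coordinate of $b_{P_N}$ is a $1/2$-shift. Hence $|Y_i-X_i-(b_{P_N})_i|$ is at most the sum of the lengths of the $i$th sides of the two boxes, intersected with $[-L,L]$. Each cut in coordinate $i$ halves the expected value of these lengths, so each has expectation at most $2L2^{-j}$. Altogether,
$$\mathbb E\min\{1,|Y-X-b|\}\lesssim L^6\delta_1^{1/5}.$$

Translate $g$ by $-b$. Both densities are now supported in the ball of radius $L^2$. Let $f_\sigma,g_\sigma$ be their convolutions with $N(0,\sigma^2I)$, and let $h_\sigma$ be a witness for this $\delta_1$-tight pair. If $C_1$ is large enough, then
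$$d(f_\sigma,g_\sigma)\lesssim L^6\delta_1^{1/5}/\sigma,\qquad\text{and so}\qquad\delta_1+d(f_\sigma,g_\sigma)\le\Lambda^{-50}.\tag{11}$$

**Convexification.** Put $\varphi=\sqrt{f_\sigma g_\sigma}=e^{-V}$. Multiplying the inequalities for $h_\sigma$ at $(x,y)$ and at $(y,x)$ gives $h_\sigma(\frac{x+y}2)\ge\sqrt{\varphi(x)\varphi(y)}$. Since $\varphi\ge\min\{f_\sigma,g_\sigma\}$, (11) gives $\int(h_\sigma-\varphi)\le\Lambda^{-50}$.

The first three derivatives of $-\log f_\sigma$ at $x$ are
$$\frac{x-m_1}{\sigma^2},\qquad\frac I{\sigma^2}-\frac{m_2}{\sigma^4},\qquad-\frac{m_3}{\sigma^6},$$
where $m_1,m_2,m_3$ are the first three cumulants of a probability measure on the support of $f$. The same holds for $g$. So the hypotheses of Proposition 4.1 hold on the ball $\Omega$ of radius $2L^2$. The mass of $\varphi$ outside $\Omega$ is at most $n\sigma^2L^{-4}$. After normalizing, we obtain a log-concave probability density $F$ with
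$$d(f_\sigma,F)+d(g_\sigma,F)\lesssim L^{-30}.\tag{12}$$
Before truncation, $f$ gave mass less than $1/2$ to every slab of width less than $1/(2\sqrt n)$. Convolution does not increase the largest mass of such a slab. Hence $F$ satisfies the hypothesis of Lemma 2.8.

**Removing the smoothing.** Let $f^{(k)}$ be $f$ smoothed in the first $k$ coordinates only, so that $f^{(0)}=f$ and $f^{(n)}=f_\sigma$. We claim that
$$\int\min\{f^{(k)},F\}\le\int\min\{f^{(k-1)},F\}+C\big(n^{3/2}\sigma^{1/4}+\sqrt{\delta_1}\big).\tag{13}$$

By Lemma 2.2, $f^{(k-1)}$ belongs to a $\delta_1$-tight pair. Consider a line in direction $e_k$. Write the restriction of $f^{(k-1)}$ to this line as $au$, where $u$ is a probability density, and let $\psi$ be the restriction of $F$. The restriction of $f^{(k)}$ is $au_\sigma$, where $u_\sigma=u*N(0,\sigma^2)$. By Lemma 2.5, $u$ is within $\eta$ of a log-concave density. Let $s$ be the standard deviation of that density.

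- If $s\ge\sqrt\sigma$, then $d(u,u_\sigma)\lesssim\sqrt\sigma+\eta$.
- If $s<\sqrt\sigma$, then by Chebyshev's inequality $u_\sigma$ has mass at most $2\sqrt\sigma+\eta$ outside an interval of length $2\sigma^{1/4}$.

In both cases,
$$\int\min\{au_\sigma,\psi\}\le\int\min\{au,\psi\}+2\sigma^{1/4}\sup\psi+Ca(\sqrt\sigma+\eta).$$
Integrating over the lines and using Lemmas 2.5 and 2.8 proves (13).

Now $d(\cdot,F)=1-\int\min\{\cdot,F\}$. Summing (13) over $k$ and using (12), we get
$$d(f,F)\lesssim L^{-30}+n^{5/2}\sigma^{1/4}+n\sqrt{\delta_1}\lesssim1/L.$$
The same argument applies to $g$. ∎

*Proof of Corollary 1.3.* Replace $A$ and $B$ by Borel subsets of full measure. Let $M\supseteq(A+B)/2$ be a Borel set with $|M|\le(1+\delta)|A|$. Apply Theorem 1.2 to the indicators of $A,B,M$, each divided by $|A|$, and put $K=\{F>1/(2|A|)\}$. On $A\triangle K$ we have $|f-F|\ge1/(2|A|)$, and the same holds for the translate of $B$. ∎

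## 6 The sharp exponent

Throughout this section, $A,B,M$ are Borel sets with
$$|A|=|B|,\qquad M\supseteq(A+B)/2,\qquad|M|\le(1+\delta)|A|.$$
We put $f=\mathbf 1_A/|A|$, $g=\mathbf 1_B/|A|$ and $h=\mathbf 1_M/|A|$. Fix $\delta_*=n^{-C}\le\delta_0$ so small that the bound in Theorem 1.2 is at most $1/100$ whenever $\delta\le\delta_*$.

### 6.1 The boundary layer

Theorem 1.2 shows that a typical chord of $A$ is not too short. By comparing the ends of the chords with their remaining parts, we turn this into an estimate whose error is only $\sqrt\delta$.

**Lemma 6.1.** *If $\delta\le\delta_*$, then $d(f,\tau_vf)\lesssim n^2\|v\|_f+\sqrt\delta$ for every $v$. The same bound holds for $d(g,\tau_vg)$.*

*Proof.* Put $f$ in standard position, so that $|v|\le\sqrt n\,\|v\|_f$. Assume $v\neq0$. For $x'\in v^\perp$, let $\ell_A(x')$ be the measure of the intersection of $A$ with the line through $x'$ in direction $v$. Define
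$$m_A(s)=|\{\ell_A>s\}|/|A|\quad(s>0),\qquad m_A(s)=0\quad(s\le0).$$
Define $m_B$ and $m_M$ in the same way, with the same denominator.

The conditional density of $f$ on a line is at most $1/\ell_A$, so its width is at least $\ell_A/2$. Lemmas 2.5 and 2.6 give
$$d(f,\tau_vf)\lesssim\mathbb E\min\{1,|v|/\ell_A\}+\sqrt\delta=\int_0^{|v|}m_A+\sqrt\delta,\tag{14}$$
where the expectation is over the line through $X\sim f$.

By the one-dimensional Brunn–Minkowski inequality, for $s,t>0$ the set $\{\ell_M>(s+t)/2\}$ contains all midpoints of $\{\ell_A>s\}$ and $\{\ell_B>t\}$. By the same inequality in $v^\perp$, the pair $(m_A,m_B)$ is $\delta$-tight on $\mathbb R$, with witness $m_M$. So $m_A$ is within $C\sqrt\delta$ of a log-concave density.

We next bound its width from below. By Theorem 1.2, $f$ is within $1/100$ of a log-concave density $F$, and Lemma 2.8 applies to $F$. The part of $A$ lying on lines with $\ell_A<\rho$ therefore has $F$-mass at most $Cn^{3/2}\rho$. For $\rho=cn^{-3/2}$, its $f$-mass is at most $1/50$. Hence
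$$\int_0^{\rho/4}m_A=\mathbb E\min\{1,\rho/(4\ell_A)\}\le\tfrac1{50}+\tfrac14<\tfrac12.$$
Since $m_A$ is nonincreasing on $(0,\infty)$, its width is at least $\rho/4$.

Lemma 2.6 now gives $\int_0^{|v|}m_A\lesssim n^{3/2}|v|+\sqrt\delta$, and (14) proves the bound for $f$. The bound for $g$ follows by symmetry, since $w_g\asymp w_f$. ∎

### 6.2 Whitney nodes

Assume that $\delta\le\delta_*$. Put $f$ in standard position, translate $B$ so that its coordinates have median $0$, and build the tree of Section 3.1. Each pair $(f_P,g_P)$ again consists of uniform densities on sets. So Lemma 6.1 applies to it whenever $\delta_P\le\delta_*$.

**Definition 6.2.** A node $P=(Q,Q')$ is a *Whitney node* if $(Q+Q')/2\subseteq M$.

We measure the error at a node by $\varepsilon_P=d(\tau_{b_P}f_P,\,g_P)$. Put $\Gamma=C(n^5+\delta_*^{-1/2})$, which is polynomial in $n$.

**Lemma 6.3.** *Every node $P$, with children $P'$ and $P''$, satisfies*
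$$\varepsilon_P\le\Gamma\sqrt{\delta_P}+\tfrac12(\varepsilon_{P'}+\varepsilon_{P''}).$$
*If $P$ is a Whitney node, then $\varepsilon_P\le\Gamma\sqrt{\delta_P}$.*

*Proof.* Both claims are trivial if $\delta_P>\delta_*/2$, so assume otherwise. By Lemmas 3.3 and 6.1,
$$d(\tau_{b_P}f_{P'},\,\tau_{b_{P'}}f_{P'})\lesssim n^5\sqrt{\delta_P},$$
and likewise for $P''$. The first claim follows because $f_P$ and $g_P$ are the averages of the densities at the two children.

Now let $P=(Q,Q')$ be a Whitney node, and put $a=|A\cap Q|=|B\cap Q'|$. Since $M$ has finite measure, both boxes are bounded. Let their side lengths be $\alpha_i$ and $\alpha_i'$. Then
$$(1+\delta_P)\,a=\left|\tfrac12(Q+Q')\right|=\sqrt{|Q||Q'|}\;\prod_{i=1}^n\frac{\alpha_i+\alpha_i'}{2\sqrt{\alpha_i\alpha_i'}}.$$
Each factor in the product is at least $1$, and $|Q|,|Q'|\ge a$. It follows that $|Q|,|Q'|\le(1+\delta_P)^2a$ and $|\alpha_i/\alpha_i'-1|\lesssim\sqrt{\delta_P}$.

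So the translation $b'$ that aligns the centres of the boxes satisfies $d(\tau_{b'}f_P,g_P)\lesssim n\sqrt{\delta_P}$. In particular, $\theta\cdot b'$ is a $Cn\sqrt{\delta_P}$-shift in every direction $\theta$. Lemmas 3.1 and 3.2 give $\|b'-b_P\|_{f_P}\lesssim n^3\sqrt{\delta_P}$, and Lemma 6.1 gives $\varepsilon_P\lesssim n^5\sqrt{\delta_P}$. ∎

The next lemma shows that the nodes that are not Whitney nodes occupy a thin layer near the boundary.

**Lemma 6.4.** *Let $p_k$ be the probability that $P_k$ is not a Whitney node, and put $s=2^{-\lfloor k/n\rfloor/3}$. Then $p_k\lesssim n^4s+n\sqrt\delta$.*

*Proof.* Write $P_k=(Q,Q')$, and draw $X,Y$ from this node.

We first show that both boxes are usually small. Each coordinate has been cut at least $\lfloor k/n\rfloor$ times. So a fixed real number lies in the $i$th side of $Q$ with probability at most $s^3$. If this side is longer than $s$ and $|X_i|\le1/s$, then it contains one of at most $2s^{-2}+3$ fixed multiples of $s$. Also, $\Pr[|X_i|>1/s]\lesssim s+\sqrt\delta$ by Lemma 2.6. The same bounds hold for $Q'$ and $Y$. Thus all sides of both boxes are at most $s$, except with probability $O(n(s+\sqrt\delta))$.

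Suppose that all sides are at most $s$ and that $P_k$ is not a Whitney node. Then there are $x\in Q$ and $y\in Q'$ with $(x+y)/2\notin M$. For every vector $u$, either $x+u\notin A$ or $y-u\notin B$. If $U$ is uniform on $[-4ns,4ns]^n$, its symmetry gives
$$\Pr[x+U\notin A]+\Pr[y+U\notin B]\ge1.$$
Moving $x$ within $Q$, or $y$ within $Q'$, changes the corresponding probability by at most $1/8$. So the sum is at least $3/4$ for all $x\in Q$ and $y\in Q'$.

The probability of this second case is therefore at most
$$\tfrac43\big(\Pr[X+U\notin A]+\Pr[Y+U\notin B]\big),$$
where $U$ is independent of everything else. By (3), $\|U\|_f\le2\|U\|_1\le8n^2s$. Lemma 6.1 now bounds the last display by $C(n^4s+\sqrt\delta)$. ∎

### 6.3 Summing over scales: Proof of Theorem 1.1

As in the proof of Corollary 1.3, we may assume that $A,B,M$ are Borel. If $\delta>\delta_*$, the theorem is trivial. Otherwise, put $N=n\lceil\frac32\log_2(1/\delta)\rceil$. Follow a random branch until it reaches a Whitney node or depth $N$, and let $T$ be the depth at which it stops.

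Iterating Lemma 6.3, and bounding the error by $1$ if the branch ends at a node that is not a Whitney node, we get
$$\varepsilon_{P_0}\le\Gamma\sum_{k=0}^N\mathbb E\Big[\mathbf 1_{T\ge k}\sqrt{\delta_{P_k}}\Big]+p_N.$$
For $k\ge1$ we have $\Pr[T\ge k]\le p_{k-1}$. The Cauchy–Schwarz inequality and (5) then give
$$\varepsilon_{P_0}\le\Gamma\sqrt\delta\,\Big(1+\sum_{k=0}^{N-1}\sqrt{p_k}\Big)+p_N.$$
By Lemma 6.4, $p_N\lesssim n^4\sqrt\delta$ and
$$\sum_{k=0}^{N-1}\sqrt{p_k}\lesssim n^2\sum_{k\ge0}2^{-\lfloor k/n\rfloor/6}+N\sqrt n\,\delta^{1/4}\lesssim n^3.$$
Hence $\varepsilon_{P_0}\lesssim n^3\Gamma\sqrt\delta$. Finally, $|A\triangle(B-b_{P_0})|=2\varepsilon_{P_0}|A|$, and the statement of the theorem is affine invariant. ∎
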